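\documentclass[12pt]{amsart}
\usepackage{amsthm,amssymb,amsfonts}
\theoremstyle{plain}\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{exam}{Example}
\newtheorem*{rema}{Remark}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\TT{\mathbb T}\def\La{\Lambda}
\def\cA{\mathcal A}\def\cD{\mathcal D}\def\cE{\mathcal E}
\def\cM{\mathcal M}\def\cO{\mathcal O}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}

\begin{document}
\title[Linear models for symmetries]{Linear models for the symmetries of a monotone toric manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

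\begin{abstract}
The symplectomorphism group of a symplectic toric manifold $(M,\omega)$ has a maximal compact subgroup $G_{\max}$, which Masuda described in terms of the moment polytope and used to bound the compact subgroups containing the torus $T$.

We show that, when $\omega$ is monotone, $G_{\max}$ also governs symmetries unrelated to $T$. The fixed point set of any homologically trivial symplectomorphism of finite order has the rational cohomology ring of the fixed point set of an element of $T$. Any homologically trivial symplectic fibration with fibre $M$ has a cohomology presentation of toric type, and $H^*(BG_{\max};\Q)$ is a retract of the ring $H^*(B\Symp(M,\omega);\Q)$. No compact Lie subgroup of $\Symp(M,\omega)$ has larger dimension than $G_{\max}$. These results follow from a rigidity theorem for the quantum differential equation of $M$.
\end{abstract}

\maketitle

\section{Introduction}

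Let $(M,\omega)$ be a \emph{symplectic toric manifold}, that is, a closed connected symplectic $2n$-manifold on which an $n$-dimensional torus $T$ acts effectively and in a Hamiltonian fashion. Its moment polytope $P$ determines it \cite{De}, so one expects to read off from $P$ which compact groups act on it. Masuda \cite{Ma} carried this out for groups containing $T$. He attached to $P$ a root system of type A which contains the root system of every such group, and he realized it by a maximal compact subgroup $G_{\max}$ of $\Symp(M,\omega)$.

His argument uses the invariant submanifolds of $T$, which are not available for an arbitrary symmetry. In this paper we treat arbitrary symmetries when $\omega$ is \emph{monotone}, meaning that $[\omega]$ is a positive multiple of $c_1(M)$. The manifolds concerned are the smooth toric Fano varieties.

Let $\mu_1,\dots,\mu_m\in H^2(M;\Z)$ be the classes dual to the submanifolds over the facets $P_1,\dots,P_m$ of $P$. The letter $\mu$ will run over the \emph{distinct} classes in this list, and $r_\mu$ denotes the multiplicity of $\mu$. The identity component $G_{\max}^0$ is the quotient of $\prod_\mu\U(r_\mu)$ by a central torus of dimension $m-n$. A \emph{primitive collection} is a minimal set $J$ of indices with $\bigcap_{i\in J}P_i=\emptyset$, and we write $\mu\in J$ if $\mu=\mu_i$ for some $i\in J$. Let $\Symp_h(M,\omega)$ be the group of symplectomorphisms acting trivially on cohomology.

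\begin{theo}\label{main}
Let $(M,\omega)$ be a monotone symplectic toric manifold.
\begin{enumerate}
\item Let $g\in\Symp_h(M,\omega)$ have finite order. There are an element $t\in T$ of the same order and a bijection $F\mapsto F'$ between the components of $M^g$ and those of $M^t$ such that the restriction maps from $H^*(M;\Q)$ to $H^*(F;\Q)$ and to $H^*(F';\Q)$ are surjective and have the same kernel. Moreover, $g$ and $t$ can be lifted to any complex line bundle so that they act by the same scalar over $F$ and $F'$, for all $F$.
\item Let $E\to B$ be a bundle over a connected CW complex with fibre $M$ and structure group $\Symp_h(M,\omega)$. There are monic homogeneous polynomials $p_\mu\in H^*(B;\Q)[z]$, of degree $r_\mu$ in $z$, such that
\[
H^*(E;\Q)\cong \bigl(H^*(B;\Q)\otimes\Sym H^2(M;\Q)\bigr)\Big/\Bigl(\prod_{\mu\in J}p_\mu(\mu)\Bigr),
\]
where $J$ runs over the primitive collections.
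\item The restriction map $H^*(B\Symp(M,\omega);\Q)\to H^*(BG_{\max};\Q)$ has a section which is a ring homomorphism. Consequently $\pi_j(G_{\max})\otimes\Q$ injects into $\pi_j(\Symp(M,\omega))\otimes\Q$ for all $j\ge1$.
\item Every compact Lie subgroup $G$ of $\Symp(M,\omega)$ satisfies $\dim G\le\dim G_{\max}$. If $G$ has no simple factor of type $B_l$ $(l\ge3)$, $G_2$, $F_4$ or $E_8$, then its Lie algebra embeds in that of $G_{\max}$.
\end{enumerate}
\end{theo}

\begin{rema}
Monotonicity is needed. The Hirzebruch surface $F_2$ has $\dim G_{\max}=4$, yet it is symplectomorphic to a product of two spheres, on which $\mathrm{SO}(3)^2$ acts. Assertion (3) fails on $\pi_1$ for a certain toric structure on $\C P^1\times\C P^2$; see \cite{KM,MT}.

The theorem does not assert that $g$ is conjugate to $t$, nor that their normal representations agree. We do not know whether the exceptions in (4) are necessary, or whether every finite subgroup of $\Symp(M,\omega)$ embeds in $G_{\max}$.
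\end{rema}

The closest earlier results are the following. McDuff and Tolman \cite{MT} prove injectivity on $\pi_1$ when $P$ has no essential mass linear function. Cho \cite{Cho} proves that all $n$-dimensional tori in $\Symp(M,\omega)$ are conjugate in the monotone case, and he computes $\Symp/\Symp_h$. For $\C P^n$, (2) is elementary and (3) goes back to Reznikov \cite{Re}; see \cite{KM,Chow} for other coadjoint orbits. For a map of $\C P^n$ of prime power order, Smith theory describes the fixed point set with coefficients modulo that prime \cite[Chapter VII]{Br}, but it says little when the order is composite. Hamiltonian maps of finite order are studied by Floer theory in \cite{AS}.

Our method is as follows. The twisted sector of $g$ in orbifold quantum cohomology carries a system of differential equations whose symbols satisfy Batyrev's relations. We prove that any such system is hypergeometric, and its exponents are the element $t$. The main step is to show that its Mellin transform has rank one. Here we use a form of Dubrovin's second structure connection \cite{Du} and the index formulas of \cite{LS,FK}. The step is a counterpart of Kapranov's description of $A$-discriminants by their Gauss map \cite{Ka}. A fibration gives a nilpotent deformation of the same system, whose exponents are the roots of the $p_\mu$. The use of Gromov--Witten invariants of families to study $\Symp$ follows \cite{Se,LO}.

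Section~\ref{s2} collects facts on monotone toric manifolds, and Section~\ref{s3} introduces quantum modules. We compute the Mellin rank in Section~\ref{s4} and prove the rigidity theorem in Section~\ref{s5}. Assertion (1) is deduced in Section~\ref{s6}, assertions (2) and (3) in Section~\ref{s7}, and assertion (4) in Section~\ref{s8}.

From now on $(M,\omega)$ is a monotone symplectic toric manifold. Cohomology has complex coefficients unless others are indicated, and a class in $H^{2j}$ is given degree $j$.

\section{Monotone toric manifolds}\label{s2}

Put $\La=H_2(M;\Z)$ and $k=m-n=\operatorname{rank}\La$. We regard $a\in H^2(M)$ as a linear function on $\La_\C=\La\otimes\C$. We write $\C[x]=\Sym H^2(M)$ for the ring of polynomial functions on $\La_\C$, and $\C(x)$ for its fraction field. Let $c=\sum_i\mu_i$ be the first Chern class.

The Delzant construction presents $M$ as $\mathcal Z/K$, where $\mathcal Z\subset\C^m$ and the torus $K=\La_\R/\La$ acts freely on $\mathcal Z$ with weights $\mu_1,\dots,\mu_m$. For a set $I$ of indices, let $M_I\subset M$ be the locus where $z_i=0$ for all $i\notin I$. It is empty or lies over a face of $P$, and the Danilov--Jurkiewicz theorem gives
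\begin{equation}\label{face}
H^*(M_I)=\C[x]\Big/\Bigl(\prod_{i\in J\cap I}\mu_i\ \Big|\ J\text{ primitive}\Bigr).
\end{equation}
The dimension of this ring is the number of vertices of the face. We set $\chi=\dim H^*(M)$.

For a vertex $v$ of $P$ put $B_v=\{i\mid v\notin P_i\}$. We use the following standard facts; see \cite{Ba1} for the last one.
\begin{enumerate}
\item[(T1)] The $\mu_i$ with $i\in B_v$ form a basis of $H^2(M;\Z)$, in which $c$ has positive coordinates. Each index belongs to some $B_v$.
\item[(T2)] Some $d\in\La$ has $\mu_i(d)>0$ for all $i$. Hence distinct classes $\mu$ are not proportional.
\item[(T3)] For each primitive collection $J$ there is $d_J\in\La$ with $\mu_i(d_J)=1$ for $i\in J$, $\mu_i(d_J)\le0$ for $i\notin J$, and $c(d_J)>0$. In particular, whether $i\in J$ depends only on the class $\mu_i$.
\end{enumerate}

\begin{lemm}\label{positive}
If $0\ne d\in\La$ and $c(d)\ge0$, then $\{i\mid\mu_i(d)>0\}$ contains a primitive collection.
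\end{lemm}

\begin{proof}
Otherwise this set misses some $B_v$, and then $c(d)<0$ by (T1).
\end{proof}

Let $\C[\La]$ be the group ring, with monomials $q^d$ of degree $c(d)$, and let $\TT=\Spec\C[\La]$. By Batyrev and Givental \cite{Ba2,Gi}, the small quantum cohomology ring of $M$ over $\C[\La]$ is
\begin{equation}\label{QH}
QH=\C[x][\mu_1^{-1},\dots,\mu_m^{-1}],\qquad q^d=\prod_i\mu_i^{\mu_i(d)}.
\end{equation}
It is a domain, and it is free of rank $\chi$ over $\C[\La]$. We put $Y=\Spec QH\subset\La_\C\times\TT$. The projection $Y\to\La_\C$ is an open embedding.

\section{Quantum modules}\label{s3}

Let $\cD$ be the ring of differential operators on $\TT$. It is generated by $\C[x]$ and $\C[\La]$, with the relations
\[
q^df(x)=f(x-d)q^d.
\]
We filter it by $\deg a=1$ for $a\in H^2(M)$ and $\deg q^d=c(d)$, so that $\gr\cD=\C[x][\La]$. The part of highest degree of an operator, a rational function or a module element is its \emph{symbol}, denoted by $\sigma$.

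Two standard facts will be used repeatedly \cite[Theorem 1.4.10 and Appendix D]{HTT}.
\begin{enumerate}
\item[(D1)] A $\cD$-module which is finitely generated over $\C[\La]$ is projective over $\C[\La]$. So it vanishes if its rank is zero.
\item[(D2)] For a finitely generated $\cD$-module, the support of the associated graded module and its multiplicities along the components of the support do not depend on the good filtration.
\end{enumerate}
Here a filtration is \emph{good} if its Rees module is finitely generated. The usual proof of (D2), by comparison of adjacent filtrations, does not require them to be bounded below.

Let $R=\bigoplus_{j\ge0}R_j$ be a finite-dimensional commutative graded algebra with $R_0=\C$.

\begin{defi}
A \emph{quantum module} over $R$ consists of the following data.
\begin{enumerate}
\item Finite-dimensional $\Q$-graded $R$-modules $H_e$ for $e\in\La_\Q/\La$, almost all zero. They define the graded $R[\La]$-module
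\[
\cA=\bigoplus_{e\in\La_\Q}q^eH_e,\qquad\deg q^e=c(e).
\]
\item Commuting operators $A_a$ of degree one on $\cA$, linear in $a\in H^2(M)$, of the form
\begin{equation}\label{divisor}
A_a=N_a+\sum_d a(d)\,q^dC_d.
\end{equation}
Here $N_a\colon H_e\to H_e$ and $C_d\colon H_e\to H_{e+d}$ are $R$-linear, and $d$ runs over finitely many elements of $\La_\Q$ with $c(d)>0$.
\end{enumerate}
\end{defi}

The $N_a$ commute and are nilpotent. Let $\partial_a$ be multiplication by $a(e)$ on $q^eH_e$. By \eqref{divisor}, $[\partial_a,A_b]$ is symmetric in $a$ and $b$, so the operators $\partial_a+A_a$ commute. Letting $a$ act by $\partial_a+A_a$ therefore makes the vector space $\cA$ into a $\cD$-module, which we call $\cM$. The filtration of $\cM$ by degree is good, and $\gr\cM$ is $\cA$ with $a$ acting by $A_a$.

\begin{defi}
A quantum module over $\C$ is \emph{toric} if $\cA$ has rank $\chi$ over $\C[\La]$ and the action of $\C[x][\La]$ on $\cA$ factors through $QH$.
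\end{defi}

\begin{lemm}\label{irred}
For a toric quantum module, $\cA$ is torsion-free of rank one over $QH$. The $\cD$-module $\cM$ is simple, and it is torsion-free over $\C[x]$.
\end{lemm}

\begin{proof}
Every non-zero element of $QH$ divides a non-zero element of $\C[\La]$, and both $QH$ and $\cA$ are free of rank $\chi$ over $\C[\La]$. This proves the first claim. Taking symbols shows that $\cM$ has no $\C[x]$-torsion.

Let $\cM'$ be a non-zero submodule of $\cM$. Then $\gr\cM'$ is a non-zero $QH$-submodule of $\cA$, so it has rank $\chi$ over $\C[\La]$. Elements with independent symbols are independent. Thus $\cM'$ has rank $\chi$, and $\cM'=\cM$ by (D1).
\end{proof}

For an invertible rational function $u(z)$ and $j\ge0$, put
\[
u^{[j]}(z)=\prod_{i=0}^{j-1}u(z-i),\qquad u^{[-j]}(z)=\prod_{i=1}^{j}u(z+i)^{-1}.
\]
Then $u^{[i+j]}(z)=u^{[i]}(z)\,u^{[j]}(z-i)$ for all integers $i,j$. When $u(z)=z$ we write $[z]_j$. For a family $p=(p_\mu)$ of monic polynomials $p_\mu\in R[z]$ of degrees $r_\mu$, put
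\[
Q_d^p=\prod_\mu p_\mu^{[\mu(d)]}(\mu)=Q_d^+/Q_d^-,
\]
where the polynomials $Q_d^+$ and $Q_d^-$ come from the factors with $\mu(d)>0$ and $\mu(d)<0$ respectively. An element $\Psi$ of an $R\otimes\cD$-module is \emph{of type $p$} if
\begin{equation}\label{type}
Q_d^-\,q^d\,\Psi=Q_d^+\,\Psi\qquad\text{for all }d\in\La.
\end{equation}

\begin{exam}
By the divisor axiom, $\cA=QH$ is a toric quantum module. We denote its $\cD$-module by $\cM_0$. Givental's mirror theorem \cite{Gi} says that $1\in\cM_0$ is of type $(z^{r_\mu})$. By Lemma~\ref{irred} we may identify
\begin{equation}\label{M0}
\cM_0=\sum_{d\in\La}\C[x]\prod_i[\mu_i]_{\mu_i(d)}\subset\C(x).
\end{equation}
These functions have poles only along the hyperplanes $\mu=-1,-2,\dots$. The degree of an element of $\cM_0$ equals its degree as a rational function.
\end{exam}

\begin{lemm}\label{generate}
If $\Psi$ is of type $p$, then $R\cD\Psi$ is generated by $\chi$ elements over $R[\La]$.
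\end{lemm}

\begin{proof}
By (T3), the relation \eqref{type} for $d=d_J$ expresses $(\prod_{i\in J}\mu_i)\Psi$ as an $R[\La]$-combination of elements $f(x)\Psi$ with $\deg f<|J|$. By \eqref{face} and induction on the degree, $f_1\Psi,\dots,f_\chi\Psi$ are generators whenever $f_1,\dots,f_\chi$ are homogeneous polynomials representing a basis of $H^*(M)$.
\end{proof}

We next recover the modules $H_e$ from $\cM$. Call $c(e)$ the \emph{level} of $q^eH_e$, and let $\widehat\cM$ consist of the formal sums having finitely many terms below each level. By \eqref{divisor}, $a$ acts on $q^eH_e$ as $a(e)+N_a$ plus terms raising the level. Hence each $y\in\widehat\cM$ is uniquely a convergent sum of generalized eigenvectors of $\C[x]$, and the one with eigenvalue $e$ has the form
\[
q^e\pi_e(y)+(\text{terms of higher level}),\qquad\pi_e(y)\in H_e.
\]
The maps $\pi_e\colon\cM\to H_e$ are surjective, and
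\[
\pi_e(ay)=(a(e)+N_a)\pi_e(y),\qquad\pi_e(q^dy)=\pi_{e-d}(y).
\]
We set $H_e=0$ for $e\in\La_\C\setminus\La_\Q$.

\begin{lemm}\label{classical}
Suppose that $\cM=R\cD\Psi$ with $\Psi$ of type $p$, and put $\psi_e=\pi_e(\Psi)$. Let $e\in\La_\C$ be such that $p_\mu(\mu(e)+j)$ is invertible in $R$ for all $\mu$ and all integers $j\ge1$. Then $\psi_e$ generates $H_e$ over $R$ and the operators $N_a$. For each $d\in\La$, the element $\psi_{e-d}$ is obtained from
\begin{equation}\label{psi}
\prod_{\mu(d)>0}p_\mu^{[\mu(d)]}(\mu(e)+N_\mu)\,\psi_e
\end{equation}
by an invertible operator. In particular \eqref{psi} vanishes when $c(d)$ is large.
\end{lemm}

\begin{proof}
Applying $\pi_e$ to \eqref{type} gives $Q_d^-(e+N)\psi_{e-d}=Q_d^+(e+N)\psi_e$. By hypothesis $Q_d^-(e+N)$ is invertible, and its inverse is a polynomial in the $N_a$ over $R$. The $\psi_{e-d}$ generate $H_e$ because $\pi_e$ is onto. They vanish for large $c(d)$ because the levels occurring in $\Psi$ are bounded below.
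\end{proof}

\section{The Mellin rank of a toric quantum module}\label{s4}

In this section and the next, $\cM$ is the $\cD$-module of a toric quantum module, and $W=\C(x)\otimes_{\C[x]}\cM$ is its Mellin transform. Our aim here is the following.

\begin{prop}\label{rankone}
$W$ is one-dimensional over $\C(x)$.
\end{prop}

This does not follow formally from the fact that $\gr\cM$ has rank one, since the filtration is unbounded below. We shall reduce it to a known statement about the filtration by order, in which $\deg q^d=0$.

\begin{theo}[\cite{LS}, {\cite[Theorem 1.3]{FK}}]\label{index}
Let $\mathcal N$ be a regular holonomic $\cD$-module with a good filtration for the order of operators. Then $\mathcal N$ and $\gr\mathcal N$ have the same rank over $\C[x]$.
\end{theo}

Indeed, Loeser and Sabbah identify the first rank with the Euler characteristic of $\mathcal N$; see also \cite[Theorem 35]{BBKP}. Franecki and Kapranov identify this Euler characteristic with the degree of the characteristic cycle over $\La_\C$, which is the second rank.

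We need a criterion for regularity. Let $w$ be the coordinate on $\mathbb P^1$.

\begin{lemm}\label{regular}
Let $S$ be a smooth variety and $\cE$ an algebraic integrable connection on a dense open subset of $S\times\mathbb P^1$. Assume that
\begin{enumerate}
\item $\cE$ is regular on the general fibre over $S$;
\item near the generic point of $S\times\{0\}$, $\cE$ has a logarithmic extension $L$ such that the induced connection $L/wL$, on an open subset of $S$, is regular.
\end{enumerate}
Then $\cE$ is regular.
\end{lemm}

\begin{proof}
We may shrink $S$. So assume that the complement $Z$ of the domain of $\cE$ contains $S\times\{0,\infty\}$ and is finite \'etale over $S$, and that $\cE$ is regular on all fibres. Then $\cE$ is regular along $Z$ by \cite[II.4.1]{Del}.

Let $\cE'$ be the regular connection with the same monodromy \cite[II.5.9]{Del}, and let $\varphi\colon\cE'\to\cE$ be a flat analytic isomorphism. It suffices to show that $\varphi$ is algebraic. Both connections are regular along $Z$, so $\varphi$ is meromorphic along $Z$. In rational frames, its entries are therefore rational functions of $w$ with a fixed algebraic denominator and numerators of bounded degree, whose coefficients are analytic on $S$. These coefficients are algebraic linear combinations of finitely many Laurent coefficients of $\varphi$ at $w=0$.

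Let $L'$ be a Deligne extension of $\cE'$ across $w=0$. It comes from a logarithmic extension to a compactification, so $L'/wL'$ is regular. Put $\mathcal H=\Hom(L',L)$. For each $\nu$, the connection $w^{-\nu}\mathcal H/w^\nu\mathcal H$ on $S$ is an iterated extension of regular connections, and so it is regular. For large $\nu$, the truncated Laurent expansion of $\varphi$ is a flat section of it. Flat sections of a regular connection are algebraic, so $\varphi$ is algebraic.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{rankone}]
Since $\cM$ is simple, all degrees in $\cA$ are congruent modulo $\Z$. We shift them so that they are integers.

\emph{Step 1: a twist.} Fix $s\in\C\setminus\Q$. For $d\in\La$, and for $y\in\cA$ homogeneous of degree $\delta$, put
\[
\tilde q^{\,d}=[c+s]_{c(d)}^{-1}\,q^d,\qquad \tilde y=[c+s]_\delta^{-1}\,y\in W,
\]
and extend $y\mapsto\tilde y$ linearly. Then $\tilde q^{\,d}\tilde q^{\,d'}=\tilde q^{\,d+d'}$ and $\tilde q^{\,d}\tilde y=(q^dy)^\sim$. The operators $\tilde q^{\,d}$ and $\C[x]$ generate a second copy $\tilde\cD$ of the ring $\cD$. It preserves the localization $\mathcal L\subset W$ of $\cM$ at the elements $c+s+j$ $(j\in\Z)$.

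These elements act invertibly on $\widehat\cM$ because $s\notin\Q$, so $\mathcal L\subset\widehat\cM$. On the part of lowest level of an element, $\tilde q^{\,d}$ acts as $q^d$ followed by an invertible operator depending only on the level and on $c(d)$. Hence $\mathcal L$ is torsion-free over the Laurent polynomials in $\tilde q$. Likewise, the part of $\tilde y$ of lowest level and, within that level, of lowest degree is a non-zero multiple of the corresponding part of $y$. So $y\mapsto\tilde y$ is injective.

\emph{Step 2: the twisted connection.} For $y$ homogeneous of degree $\delta$ we have
\[
a\,\tilde y=(\partial_ay)^\sim+(c+s-\delta)\,(A_ay)^\sim .
\]
Let $\Delta$ be the degree operator on $\cA$, and write $\Delta=\partial_c+\Theta$, where $\Theta$ is $\C[\La]$-linear. Taking $a=c$ gives
\[
c\,\bigl((1-A_c)y\bigr)^\sim=\bigl((\partial_c-A_c(\Delta-s))y\bigr)^\sim .
\]
We shall see in Step 3 that $\det(1-A_c)\ne0$. It follows that $y\mapsto\tilde y$ identifies $\cE=\cA[\det(1-A_c)^{-1}]$ with a $\tilde\cD$-submodule of the corresponding localization of $\mathcal L$. The class $a$ acts on $\cE$ by the operator $\nabla_a$ given by
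\begin{equation}\label{nabla}
\begin{split}
(1-A_c)^{-1}\nabla_c(1-A_c)&=\partial_c-(1-A_c)^{-1}A_c(\Theta-s),\\
\nabla_a&=\partial_a+(\nabla_c+s+1-\Delta)A_a.
\end{split}
\end{equation}

\emph{Step 3: $\cE$ is regular.} Split $\La=\ker c\oplus\Z d_0$ with $c(d_0)>0$. Then $\TT=S\times\C^*$, with coordinate $w=q^{d_0}$ on $\C^*$. We verify the hypotheses of Lemma~\ref{regular}.

Parametrize a fibre by $q^d=\tau^{c(d)}q_0^d$. Choose a $\C[\La]$-basis of $\cA$ consisting of homogeneous elements $y_b$ of the summands $q^eH_e$. In the frame $\tau^{-\deg y_b}y_b$ we have $A_c=\tau A$ with $A$ constant, and the right side of the first line of \eqref{nabla} becomes
\[
\tau\frac{d}{d\tau}-\Theta-(1-\tau A)^{-1}\tau A(\Theta-s).
\]
The matrix $A$ is diagonalizable for general $q_0$, because $QH$ is a domain. So this system is Fuchsian, which is hypothesis (1).

Take $L=\bigoplus_{c(e)\ge0}q^eH_e$. Filter $L/wL$ first by the level and then by the degree in $H_e$. Each $A_a$ strictly raises this finite filtration. Hence $1-A_c$ is invertible on $L$ near $w=0$. By \eqref{nabla}, each $\nabla_a$ preserves $L$ there, preserves the filtration of $L/wL$, and acts as $\partial_a$ on its graded pieces. These pieces are regular connections on $S$, which gives hypothesis (2).

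\emph{Step 4: the rank.} Choose $0\ne v\in\cA$ homogeneous of non-negative degree. Then $v\in\C[x]\tilde v$, so $\mathcal N=\tilde\cD v$ is contained in $\cE$ and is regular holonomic. Inverting the non-zero elements of $\C[x]$ in $\cD$ or in $\tilde\cD$ gives the same ring $\cD(x)$, and $\cD(x)v=W$. By Theorem~\ref{index}, $\dim W$ is the rank of $\gr\mathcal N$ over $\C[x]$.

The filtration of $\cD$ extends to $\cD(x)$, and $\tilde q^{\,d}$ has degree zero in it. So the order filtration of $\tilde\cD$ extends to the same filtration of $\cD(x)$. Give $\tilde\cD v$ and $\cD v$ the filtrations generated by $v$. After the non-zero homogeneous polynomials are inverted, both associated graded modules become the quotient of $\gr\cD(x)$ by the symbols of the annihilator of $v$. Hence they have the same rank over $\C[x]$. Finally $\cD v=\cM$, so by (D2) and Lemma~\ref{irred} the module $\gr(\cD v)$ has support $Y$ and multiplicity one. Its rank over $\C[x]$ is one.
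\end{proof}

\section{Rigidity of toric quantum modules}\label{s5}

\begin{theo}\label{rigid}
For every toric quantum module there are $\beta_1,\dots,\beta_m\in\C$ such that $\cM$ is generated by an element $\Psi$ of type $p$, where
\[
p_\mu(z)=\prod_{i:\ \mu_i=\mu}(z-\beta_i).
\]
\end{theo}

We use the Ore--Sato theorem \cite[Appendix]{Sa}, \cite[Corollary 2.8.5]{Pa}. It says that any family $Q_d\in\C(x)^\times$ with $Q_{d+d'}(x)=Q_d(x)Q_{d'}(x-d)$ is the product of $f(x-d)/f(x)$, for some $f\in\C(x)^\times$, with a family of the form
\begin{equation}\label{OS}
\lambda(d)\prod_j[\ell_j-\beta_j]_{\ell_j(d)}.
\end{equation}
Here $\lambda\colon\La\to\C^*$ is a character, the $\ell_j$ are finitely many primitive integral linear forms, and $\beta_j\in\C$. No negative exponents are needed, because
\begin{equation}\label{reflection}
[z]_i\,[-z-1]_{-i}=(-1)^i.
\end{equation}

By Proposition~\ref{rankone}, $W$ has a generator $\Psi$ with $q^d\Psi=Q_d\Psi$, where $Q_d$ is of the form \eqref{OS}. Replacing $\Psi$ by $(\ell_j-\beta_j)\Psi$ replaces $\beta_j$ by $\beta_j+1$. Using this and \eqref{reflection}, we arrange that
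\begin{enumerate}
\item[(N)] two families of hyperplanes $\ell_j-\beta_j\in\Z$ and $\ell_{j'}-\beta_{j'}\in\Z$ coincide only if $\ell_j=\ell_{j'}$ and $\beta_j=\beta_{j'}$.
\end{enumerate}

\begin{lemm}\label{codim}
For every non-zero linear form $\ell$ there is $h\in\C[x]$ such that $h\Psi\in\cM$ and $\ell$ does not divide $\sigma(h)$.
\end{lemm}

\begin{proof}
Consider the non-zero ideal $\mathfrak a=\{h\in\C[x]\mid h\Psi\in\cM\}$. Suppose that it vanishes on an irreducible hypersurface $V$. Then every $f\in\C(x)$ with $f\Psi\in\cM$ vanishes along $V$, since its numerator lies in $\mathfrak a$. Fix $0\ne h\in\mathfrak a$. It follows that $h(x-d)Q_d$ vanishes along $V$ for every $d$.

If $V$ belongs to none of the families in (N), no $Q_d$ vanishes along $V$. If it belongs to the $j$th family, $Q_d$ can vanish along $V$ only when $\ell_j(d)>0$. In both cases $h$ vanishes on infinitely many translates of $V$, which is impossible. Thus $\mathfrak a$ is the unit ideal or has codimension at least two. The same holds for the ideal of its symbols, which therefore is not contained in $(\ell)$.
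\end{proof}

\begin{lemm}\label{nopairs}
No two of the forms $\ell_j$ are opposite.
\end{lemm}

\begin{proof}
Suppose that both $\ell$ and $-\ell$ occur. Collecting their factors, write
\[
Q_d=Q_d'\cdot u^{[\ell(d)]}(\ell),\qquad u=u_+/u_-,
\]
where $u_+$ and $u_-$ are non-constant polynomials in one variable. By (N), no root of $u_+$ is congruent modulo $\Z$ to a root of $u_-$. Let $\cO$ be the ring of fractions $f/f'$ such that $\ell$ does not divide $\sigma(f')$. The $Q_d'$ are units of $\cO$, and no element of $\cO$ has a pole along a hyperplane on which $\ell$ is constant.

Consider the $\cO$-linear map
\[
\bigoplus_{i\in\Z}\cO X^i\to\C(x),\qquad X^i\mapsto u^{[i]}(\ell).
\]
We claim that its kernel is spanned by the elements
\[
L_i=u_-(\ell-i)X^{i+1}-u_+(\ell-i)X^i.
\]
Indeed, let $\sum_{i=i_0}^{i_1}f_iX^i$ lie in the kernel, with $i_1>i_0$. Dividing the resulting identity by $u^{[i_1]}(\ell)$ shows that $u_-(\ell-i_1+1)$ divides $f_{i_1}$ in $\cO$. We subtract a multiple of $L_{i_1-1}$ and conclude by induction on $i_1-i_0$.

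Give $X$ the degree of $u$. By the claim, the symbol of any element of the kernel is a multiple of $\sigma(u_-)X-\sigma(u_+)$, with coefficients having no pole along $\ell=0$. So this symbol vanishes on $\ell=0$.

Now let $D=\sum_df_d(x)q^d\in\cD$ annihilate $\Psi$. Then $\sum_df_dQ_d'X^{\ell(d)}$ lies in the kernel. Each $Q_d'X^{\ell(d)}$ has degree $\deg Q_d=c(d)$; see \eqref{symbols} below. Hence $\sigma(D)$ vanishes on the $k$-dimensional irreducible set
\[
Z=\{(x,q)\mid x\text{ general in }\ker\ell,\ \ q^d=\sigma(Q_d')(x)X^{\ell(d)}\text{ for some }X\in\C^*\}.
\]
Take $h$ as in Lemma~\ref{codim}. If $D$ annihilates $h\Psi$, then $\sigma(D)\sigma(h)$ vanishes on $Z$, and so does $\sigma(D)$. Since $h\Psi$ generates $\cM$, (D2) gives $Z\subset Y$. This is absurd, as $Y\cap\{\ell=0\}$ has dimension less than $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
For $0\ne v=f\Psi\in\cM$ we have $q^dv=f(x-d)f(x)^{-1}Q_d\,v$. Clear denominators and take symbols in the torsion-free $QH$-module $\cA$. Without any use of Lemma~\ref{nopairs}, this gives
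\begin{equation}\label{symbols}
\sigma(Q_d)=\lambda(d)\prod_j\ell_j^{\ell_j(d)}=\prod_i\mu_i^{\mu_i(d)}.
\end{equation}
By Lemma~\ref{nopairs} and unique factorization, the $\ell_j$ are $\mu_1,\dots,\mu_m$ in some order, and $\lambda=1$. So $\Psi$ is of type $p$. We have $\cM\subset\cD\Psi$ because $\cM$ is simple, and equality follows from Lemma~\ref{generate} and (D1).
\end{proof}

\section{The fixed point set of a periodic symplectomorphism}\label{s6}

Let $g\in\Symp_h(M,\omega)$ have order $N$. Since $M$ is simply connected, a line bundle with a connection of $g$-invariant curvature admits a lift of $g$ preserving the connection. After rescaling, the $N$th power of the lift is the identity. Choose such lifts for a basis of $H^2(M;\Z)$, and take tensor products to obtain lifts to the line bundles $L_a$ of all integral classes $a$. For a component $F$ of $M^g$, define $e(F)\in\frac1N\La/\La$ by the condition that
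\begin{equation}\label{weight}
\text{$g$ acts on $L_a|_F$ by }\exp\bigl(-2\pi\sqrt{-1}\,a(e(F))\bigr).
\end{equation}

We recall the small quantum cohomology of the symplectic orbifold $[M/\langle g\rangle]$, constructed by Chen and Ruan \cite[Theorems A--D]{CR}, \cite{CR2}. It is an associative graded Frobenius superalgebra with one sector for each power of $g$. The product of the sectors of $g^i$ and $g^j$ lies in the sector of $g^{i+j}$. The untwisted sector is the quantum cohomology of $M$, since $g$ acts trivially on $H^*(M)$. The sectors of $g$ and $g^{-1}$ are copies of $H^*(M^g)$, with degrees shifted by the ages, and they are dual to each other.

By the divisor axiom, multiplication by $a\in H^2(M)$ on the sector of $g$ has the form \eqref{divisor}, with $N_a$ the cup product by $a$. Monotonicity gives $c(d)>0$. The grading bounds $c(d)$, so the sum is finite by Gromov compactness. Finally, the degree of a line bundle on an orbifold curve is congruent modulo $\Z$ to the sum of its ages at the marked points. Therefore $C_d$ maps $H^*(F)$ into the sum of the $H^*(F_1)$ with $e(F_1)=e(F)+d$. (With the opposite convention for labelling sectors, use the sector of $g^{-1}$.)

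The next argument is the familiar one from semisimple equivariant topological field theory; compare \cite{Tu}.

\begin{lemm}\label{sector}
$M^g$ has no odd cohomology, and the spaces
\[
H_e=\bigoplus_{e(F)=e}H^*(F)
\]
form a toric quantum module.
\end{lemm}

\begin{proof}
Extend scalars to an algebraically closed field $\mathbb K$ containing $\C[\La_\Q]$. By \eqref{QH}, the untwisted sector becomes $\mathbb K^\chi$. Let $\varepsilon$ be one of its $\chi$ primitive idempotents, and let $y\ne0$ and $y'$ lie in $\varepsilon*H^*(M^g;\mathbb K)$. By duality there is $y^\vee$ in the sector of $g^{-1}$ with $y*y^\vee=\varepsilon$. Since $y^\vee*y'\in\mathbb K\varepsilon$, we obtain
\[
y'=(y*y^\vee)*y'=y*(y^\vee*y')\in\mathbb Ky.
\]
Hence $\dim H^*(M^g)\le\chi$. On the other hand, the Euler characteristic of $M^g$ is the Lefschetz number of $g$, which is $\chi$. So $H^*(M^g)$ is even and has dimension $\chi$. The remaining conditions were checked above.
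\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} (1)]
Let $\beta_i$ and $\Psi$ be given by Theorem~\ref{rigid}. For $e\in\La_\C/\La$ put
\[
I(e)=\{i\mid\mu_i(e)-\beta_i\in\Z\}.
\]
By (T2), $e$ has a representative with $\operatorname{Re}(\mu_i(e)-\beta_i)\ge0$ for all $i$, and Lemma~\ref{classical} applies to it. When $d$ is a large multiple of $d_J$, the operator in \eqref{psi} is $\prod_{i\in J\cap I(e)}N_{\mu_i}$ times an invertible operator. By \eqref{face}, $H_e$ is therefore a cyclic module over $H^*(M_{I(e)})$. In particular
\begin{equation}\label{ineq}
\dim H_e\le\dim H^*(M_{I(e)}).
\end{equation}
The right side counts the vertices $v$ with $B_v\subset I(e)$. By (T1), each vertex is counted for exactly one $e\in\La_\C/\La$. So both sides of \eqref{ineq} sum to $\chi$, and equality holds for every $e$.

Consequently the ring homomorphism $\C[x]\to H_e$ induces an isomorphism $H^*(M_{I(e)})\cong H_e$. Thus there is exactly one component $F$ with $e(F)=e$ when $M_{I(e)}\ne\emptyset$, and none otherwise. We put $F'=M_{I(e(F))}$. The statement about restriction maps follows over $\C$, and hence over $\Q$.

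Each index $i$ lies in some $B_v$, and thus in some $I(e(F))$. So $\beta_i\in\frac1N\Z$. Let $t\in T$ be induced by the diagonal matrix with entries $\exp(2\pi\sqrt{-1}\beta_i)$. Then $t^N=1$. This matrix agrees with the element $e\in K$ exactly on the part of $\mathcal Z$ lying over $M_{I(e)}$. Hence the $F'$ are the components of $M^t$, and the matrix acts on $L_a|_{F'}$ by the scalar \eqref{weight}.

It remains to show that $t^j=1$ implies $g^j=1$. If $t^j=1$, then $j\,e(F)$ does not depend on $F$. Apply what we have proved to $g^j$. The components of its fixed point set are distinguished by their classes in $\La_\Q/\La$, so $g$ preserves each of them. It acts trivially on their cohomology, which is even and comes from $M$, so it has a fixed point in each. All these components thus have the class $j\,e(F)$, and there is only one. Its model is a connected fixed point set of an element of $T$, which must be $M$. So the component has dimension $2n$, and $g^j=1$.
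\end{proof}

\section{Symplectic fibrations with fibre $M$}\label{s7}

Let $E\to B$ be a bundle with fibre $M$ and structure group $\Symp_h(M,\omega)$. The class $c$ extends to $E$ and satisfies the hard Lefschetz theorem on $M$. By Blanchard's theorem \cite{Bl}, $H^*(E)\cong H^*(B)\otimes H^*(M)$ as an $H^*(B)$-module. We fix a linear lift $H^2(M;\Q)\to H^2(E;\Q)$ and denote lifted classes by the same letters.

Assume first that $B$ is a closed connected oriented manifold. The Gromov--Witten invariants of spheres in the fibres \cite{LO} define an associative graded $H^*(B)$-bilinear product on $H^*(E)[\La]$. It is defined over $\Q$, deforms the cup product, satisfies the divisor axiom and is compatible with pull-back. Thus $\cA=H^{\rm ev}(E)[\La]$ is a quantum module over $R=H^{\rm ev}(B)$.

The filtration of $\cM$ by the submodules $R_{\ge j}\cM$ has quotients $R_j\otimes\cM_0$, and that of $\cA$ has quotients $R_j\otimes QH$. So both modules are torsion-free over $\C[x]$, and after tensoring with $\C(x)$ both are free over $R\otimes\C(x)$ on the generator $1$. Again we write $W=\C(x)\otimes_{\C[x]}\cM$. Note that $\cM\cap R_{\ge j}W=R_{\ge j}\cM$.

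\begin{theo}\label{family}
There are unique monic homogeneous polynomials $p_\mu\in R[z]$, of degrees $r_\mu$, such that
\begin{equation}\label{relation}
q^d=\prod_\mu p_\mu(\mu)^{\mu(d)}\qquad(d\in\La)
\end{equation}
in the ring $\C(x)\otimes_{\C[x]}\cA$. Moreover $\prod_{\mu\in J}p_\mu(\mu)=0$ in $H^*(E)$ for every primitive collection $J$.
\end{theo}

Write $q^d\cdot1=Q_d^E\cdot1$ in $W$. Clearing denominators and taking symbols shows that $Q_d^E$ has total degree $c(d)$, the grading of $R$ included, and that $q^d=\sigma(Q_d^E)$ in $\C(x)\otimes\cA$. Modulo $R_{>0}$ we have $Q_d^E=\prod_i[\mu_i]_{\mu_i(d)}$. The logarithm of the ratio of these two functions is an additive cocycle of $\La$ with values in $R_{>0}\otimes\C(x)$.

We apply the additive Ore--Sato theorem \cite{CKW}. It says that a family $f_d\in\C(x)$ with $f_{d+d'}(x)=f_d(x)+f_{d'}(x-d)$ is the sum of a coboundary and of finitely many families
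\[
\sum_{i=0}^{\ell(d)-1}u(\ell-i),
\]
with $\ell$ a primitive integral form and $u\in\C(z)$. For $\ell(d)<0$ the sum means $-\sum_{i=\ell(d)}^{-1}$. We obtain a generator $\Psi$ of $W$, congruent to $1$ modulo $R_{>0}$, such that
\begin{equation}\label{deformed}
q^d\Psi=\prod_\ell p_\ell^{[\ell(d)]}(\ell)\,\Psi,\qquad p_\ell=z^{r_\ell}\exp u_\ell,\quad u_\ell\in R_{>0}\otimes\C(z).
\end{equation}
Here $\ell$ runs over a finite set of pairwise non-proportional forms which contains the classes $\mu$, and $r_\ell=0$ for the other forms. By changing $\Psi$, we may add a difference $f(z)-f(z-1)$ to $u_\ell$. So we may assume that $u_\ell$ vanishes at infinity, has at most one pole in each class modulo $\Z$, and has no pole at a non-zero integer.

The next two lemmas are proved by induction on $j$, working modulo $R_{>j}$. In both we write $p_\ell=p_\ell'+\epsilon_\ell$, where $p_\ell'$ has coefficients in $R_{<j}$ and $\epsilon_\ell$ has coefficients in $R_j$. The product in \eqref{deformed} is then the corresponding product for $p'$ multiplied by $1+\Sigma_d$, where
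\[
\Sigma_d=\sum_\ell\sum_{i=0}^{\ell(d)-1}\frac{\epsilon_\ell(\ell-i)}{(\ell-i)^{r_\ell}}.
\]

\begin{lemm}\label{poly}
Each $p_\ell$ is a monic polynomial of degree $r_\ell$. Thus $\Psi$ is of type $p=(p_\mu)$. Moreover $\cM=R\cD\Psi$.
\end{lemm}

\begin{proof}
Since $u_\ell$ vanishes at infinity, we only need to show that $p_\ell$ has no pole. By induction the $p_\ell'$ are polynomials. Write $Q_d^{p'}=Q_d^+/Q_d^-$, and choose $0\ne h\in\C[x]$ with $h\Psi\in\cM$. The element
\[
h(x)Q_d^-q^d(h\Psi)-h(x-d)Q_d^+(h\Psi)=h(x)h(x-d)\,Q_d^+\,\Sigma_d\,\Psi
\]
lies in $\cM\cap R_jW=R_j\otimes\cM_0$. On the right side we may reduce $Q_d^+$ and $\Psi$ modulo $R_{>0}$.

Suppose that $\epsilon_\ell$ has a pole at $\alpha$. Then $\alpha=0$ or $\alpha\notin\Z$. For $0\le i<\ell(d)$, the function $Q_d^+\Sigma_d$ has a pole along $\ell=\alpha+i$. Indeed, only one term of $\Sigma_d$ is singular there, and $Q_d^+$ cancels at most its denominator $(\ell-i)^{r_\ell}$. If $i$ and $\ell(d)-i$ are both large, then $h(x)h(x-d)$ does not vanish on this hyperplane. We obtain an element of $\cM_0$ with a pole along it, contrary to \eqref{M0}.

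The module $W/R\cD\Psi$ is $\C[x]$-torsion, whereas every composition factor of $\cM$ is $\cM_0$. Hence $\cM\subset R\cD\Psi$. Equality follows from Lemma~\ref{generate} and (D1).
\end{proof}

Lemma~\ref{classical} now applies with $e=0$. Taking for $d$ a large multiple of $d_J$ gives
\begin{equation}\label{SR}
\prod_{\mu\in J}p_\mu(N_\mu)\,\psi_0=0.
\end{equation}
By Lemmas~\ref{positive} and~\ref{classical}, it follows that $\psi_{-d}=0$ whenever $d\ne0$ and $c(d)\ge0$. Therefore
\begin{equation}\label{plus}
\text{$\Psi$ involves only monomials $q^e$ with $e=0$ or $c(e)>0$.}
\end{equation}

\begin{lemm}\label{degree}
After multiplication by a unit of $R$ we have $\Psi=1$. Each $p_\mu$ has total degree $r_\mu$.
\end{lemm}

\begin{proof}
Assume both statements modulo $R_{\ge j}$. Then $\Psi=1+f$ modulo $R_{>j}$, with $f\in R_j\otimes\cM_0$, and \eqref{deformed} gives
\[
Q_d^E/Q_d^{p'}-1=\Sigma_d+f(x)-f(x-d).
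\]
The left side has total degree at most $0$. So the right side has degree at most $-j$ in $x$.

By \eqref{plus}, each component of $f$ is constant or has degree at least one. In the second case $f(x)-f(x-d)$ would have non-negative degree for some $d$. This is impossible, since $\Sigma_d$ has negative degree. So $f\in R_j$, and we divide $\Psi$ by $1+f$.

If the $\epsilon_\mu$ are not all zero, let $-i<0$ be the largest degree in $z$ of the functions $\epsilon_\mu/z^{r_\mu}$, and let $b_\mu$ be their coefficients of $z^{-i}$. The part of $\Sigma_d$ of degree $-i$ is $\sum_\mu\mu(d)b_\mu\mu^{-i}$. By (T2), it is non-zero for some $d$. Hence $i\ge j$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{family}]
By Lemma~\ref{degree}, $Q_d^E=Q_d^p$ and $\psi_0=1$. Replace each $p_\mu$ by its homogeneous part of total degree $r_\mu$. Taking symbols gives \eqref{relation}, and the top degree part of \eqref{SR} gives the relation in $H^*(E)$.

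The right side of \eqref{relation}, viewed in $R\otimes\C(x)$, is $\sigma(Q_d^E)$. It determines $\sum_\mu\mu(d)\log(p_\mu(\mu)/\mu^{r_\mu})$. Each logarithm is a polynomial in $1/\mu$ without constant term, so uniqueness follows from (T2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} (2)]
By uniqueness, the $p_\mu$ have rational coefficients and are compatible with pull-back. A finite complex is a homotopy retract of a closed oriented manifold, and the rational cohomology of a CW complex is the limit of that of its finite subcomplexes. So the $p_\mu$ are defined, and satisfy the stated relations, over any $B$. The ring presented in (2) maps onto $H^*(E;\Q)$. By \eqref{face} it is generated over $H^*(B;\Q)$ by $\chi$ elements which map to a basis. Hence the map is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} (3)]
Since $T=(S^1)^m/K$, the ring $H^*(BT;\Q)$ consists of the polynomials in $y_1,\dots,y_m$ invariant under the translations $y_i\mapsto y_i+\mu_i(b)$, $b\in\La_\Q$. The subring $H^*(BG^0_{\max};\Q)$ consists of those which are symmetric in each block $\{y_i\mid\mu_i=\mu\}$. For the universal bundle, the formal substitution
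\[
\prod_{\mu_i=\mu}(z+y_i)=p_\mu(z)
\]
defines a ring homomorphism
\[
\kappa\colon H^*(BG^0_{\max};\Q)\to H^*(B\Symp_h(M,\omega);\Q).
\]
A change of the lift of $H^2(M)$ replaces $p_\mu(z)$ by $p_\mu(z-\mu(b))$, with $b\in\La\otimes H^2(B;\Q)$. So $\kappa$ does not depend on the lift.

Over $BT$, the equivariant classes of the submanifolds over the facets have the form $\tau_i=\mu_i+y_i$. Givental's equivariant form of \eqref{QH} is $q^d=\prod_i\tau_i^{\mu_i(d)}$ \cite{Gi}. By uniqueness, $p_\mu=\prod_{\mu_i=\mu}(z+y_i)$ for this bundle. Thus $\kappa$ is a section of the restriction map.

A symplectomorphism preserves the quantum product. By \eqref{QH} and unique factorization, it permutes the classes $\mu$ and preserves their multiplicities. A corresponding permutation of the coordinates preserves $\mathcal Z=\{\sum_i(|z_i|^2-\mathrm{const})\mu_i=0\}$ and defines an element of $G_{\max}$. Hence $\Symp/\Symp_h$ is the finite group $\Gamma=G_{\max}/G^0_{\max}$, as was shown differently in \cite[Corollary C]{Cho}. By uniqueness again, $\kappa$ is $\Gamma$-equivariant. Passing to $\Gamma$-invariants gives the required section. The statement on homotopy groups follows because the rational Hurewicz map of $BG^0_{\max}$ is injective.
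\end{proof}

\section{Compact Lie subgroups of $\Symp(M,\omega)$}\label{s8}

Let $G$ be a compact connected Lie subgroup of $\Symp(M,\omega)$, and let $S$ be a maximal torus of $G$, with Lie algebra $\mathfrak s$. Apply Theorem~\ref{main} (2) to the Borel construction over $BG$. We regard the coefficients of the $p_\mu$ as polynomials on $\mathfrak s$ invariant under the Weyl group.

\begin{lemm}\label{split}
There are $y_1,\dots,y_m\in\mathfrak s^*$ such that $p_\mu=\prod_{\mu_i=\mu}(z+y_i)$. The resulting map $y\colon\mathfrak s\to\R^m/\La_\R=\operatorname{Lie}T$ is injective.
\end{lemm}

\begin{proof}
Evaluate the coefficients at $\xi\in\mathfrak s$. The localization theorem gives
\begin{equation}\label{local}
\C[x]\Big/\Bigl(\prod_{\mu\in J}p_\mu(\mu)\big|_\xi\Bigr)\cong H^*(M^\xi),
\end{equation}
where $M^\xi$ is the zero set of $\xi$. For general $\xi$, the points of the spectrum of this ring are the $w_F(\xi)$, where $F$ runs over the components of $M^S$. Here the linear map $w_F\colon\mathfrak s\to\La_\R$ is obtained by restricting the lifted classes to a point of $F$.

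Given $\mu$, choose a vertex $v$ such that $\mu$ occurs in the basis indexed by $B_v$. Define $x\in\La_\C$ by giving each class of this basis the value of any root of its polynomial. Every primitive collection meets $B_v$, so $x$ lies in the spectrum. Hence every root of $p_\mu|_\xi$ is one of the numbers $\mu(w_F(\xi))$, and $p_\mu$ is a product of real linear factors.

If $y(\xi)\in\La_\R$, a translation identifies the left side of \eqref{local} with $H^*(M)$. Then $M^\xi$ is connected. So the Hamiltonian of $\xi$ has a single critical value, and $\xi=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} (4)]
We may assume that $G$ is connected. Write its Lie algebra as $\mathfrak g=\mathfrak z\oplus\bigoplus_j\mathfrak g_j$, with $\mathfrak z$ the centre and the $\mathfrak g_j$ simple. Each block $\{y_i\mid\mu_i=\mu\}$ is invariant under the Weyl group as a multiset, and we split it into orbits $O$. Such an orbit is the product of a point $z_O\in\mathfrak z^*$ and of Weyl group orbits $O_j$ of the simple factors. By Lemma~\ref{split}, the map
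\begin{equation}\label{centre}
(z_O)_O\colon\mathfrak z\to\Bigl(\bigoplus_O\R\Bigr)\Big/\La_\R
\end{equation}
is injective, and each $j$ has $O_j\ne\{0\}$ for some $O$.

Suppose that $O_j\ne\{0\}$. This orbit spans and has sum zero, so $\mathfrak g_j$ has rank at most $|O_j|-1$. Each root $\alpha$ of $\mathfrak g_j$ is a positive multiple of $\lambda-s_\alpha\lambda$ for some $\lambda\in O_j$, so there are at most $|O_j|(|O_j|-1)$ roots. Thus $\dim\mathfrak g_j\le|O_j|^2-1$. Since $\sum_j(|O_j|^2-1)\le|O|^2-1$, we conclude that
\[
\dim G\le\sum_O|O|^2-k\le\sum_\mu r_\mu^2-k=\dim G_{\max}.
\]

For the types $A_l$, $C_l$, $D_l$, $E_6$ and $E_7$, a non-zero Weyl group orbit has at least $l+1$, $2l$, $2l$, $27$ and $56$ elements respectively. Each of these numbers is the dimension of a non-trivial representation. Suppose that only these types occur. The direct sum of these representations, completed by trivial ones, embeds the sum of the $\mathfrak g_j$ with $O_j\ne\{0\}$ in $\mathfrak{su}(|O|)$. Let $\mathfrak z$ act on $\C^{|O|}$ by the scalar $\sqrt{-1}\,z_O$. We obtain a homomorphism
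\[
\mathfrak g\to\Bigl(\bigoplus_\mu\mathfrak u(r_\mu)\Bigr)\Big/\La_\R=\operatorname{Lie}G_{\max}.
\]
Its kernel is an ideal containing no simple factor, so it lies in $\mathfrak z$. It is zero because \eqref{centre} is injective.
\end{proof}

\begin{thebibliography}{BBKP}
\bibitem[AS]{AS} M. Atallah and E. Shelukhin, \emph{Hamiltonian no-torsion}, Geom. Topol. 27 (2023).
\bibitem[Ba1]{Ba1} V. Batyrev, \emph{On the classification of smooth projective toric varieties}, Tohoku Math. J. 43 (1991).
\bibitem[Ba2]{Ba2} V. Batyrev, \emph{Quantum cohomology rings of toric manifolds}, Ast\'erisque 218 (1993).
\bibitem[BBKP]{BBKP} T. Bitoun, C. Bogner, R. P. Klausen and E. Panzer, \emph{Feynman integral relations from parametric annihilators}, arXiv:1712.09215.
\bibitem[Bl]{Bl} A. Blanchard, \emph{Sur les vari\'et\'es analytiques complexes}, Ann. Sci. \'Ecole Norm. Sup. 73 (1956).
\bibitem[Br]{Br} G. Bredon, \emph{Introduction to Compact Transformation Groups}, Academic Press, 1972.
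\bibitem[CKW]{CKW} S. Chen, C. Koutschan and Y. Wang, \emph{How to generate all possible rational Wilf--Zeilberger forms?}, arXiv:2405.02430.
\bibitem[CR1]{CR} W. Chen and Y. Ruan, \emph{Orbifold Gromov--Witten theory}, Contemp. Math. 310 (2002); arXiv:math/0103156.
\bibitem[CR2]{CR2} W. Chen and Y. Ruan, \emph{A new cohomology theory of orbifold}, Comm. Math. Phys. 248 (2004).
\bibitem[Cho]{Cho} Y. Cho, \emph{Uniqueness of toric structures on monotone symplectic manifolds}, arXiv:2612.44084.
\bibitem[Chow]{Chow} C. H. Chow, \emph{Quantum characteristic classes, moment correspondences and the Hamiltonian groups of coadjoint orbits}, arXiv:2107.08576.
\bibitem[Dg]{Del} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.
\bibitem[Dz]{De} T. Delzant, \emph{Hamiltoniens p\'eriodiques et images convexes de l'application moment}, Bull. Soc. Math. France 116 (1988).
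\bibitem[Du]{Du} B. Dubrovin, \emph{Geometry of 2D topological field theories}, in Lecture Notes in Math. 1620, Springer, 1996.
\bibitem[FK]{FK} J. Franecki and M. Kapranov, \emph{The Gauss map and a noncompact Riemann--Roch formula for constructible sheaves on semiabelian varieties}, Duke Math. J. 104 (2000).
\bibitem[Gi]{Gi} A. Givental, \emph{A mirror theorem for toric complete intersections}, in Progr. Math. 160, Birkh\"auser, 1998.
\bibitem[HTT]{HTT} R. Hotta, K. Takeuchi and T. Tanisaki, \emph{$D$-modules, Perverse Sheaves, and Representation Theory}, Birkh\"auser, 2008.
\bibitem[Ka]{Ka} M. Kapranov, \emph{A characterization of $A$-discriminantal hypersurfaces in terms of the logarithmic Gauss map}, Math. Ann. 290 (1991).
\bibitem[KM]{KM} J. K\c{e}dra and D. McDuff, \emph{Homotopy properties of Hamiltonian group actions}, Geom. Topol. 9 (2005).
\bibitem[LO]{LO} H.-V. L\^e and K. Ono, \emph{Parameterized Gromov--Witten invariants and topology of symplectomorphism groups}, Adv. Stud. Pure Math. 52 (2008); arXiv:0704.3899.
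\bibitem[LS]{LS} F. Loeser and C. Sabbah, \emph{Caract\'erisation des $\cD$-modules hyperg\'eom\'etriques irr\'eductibles sur le tore}, I and II, C. R. Acad. Sci. Paris 312 (1991) and 315 (1992).
\bibitem[Ma]{Ma} M. Masuda, \emph{Symmetry of a symplectic toric manifold}, J. Symplectic Geom. 8 (2010).
\bibitem[MT]{MT} D. McDuff and S. Tolman, \emph{Polytopes with mass linear functions, part I}, arXiv:0807.0900.
\bibitem[Pa]{Pa} G. Payne, \emph{Multivariate hypergeometric terms}, arXiv:1412.7214.
\bibitem[Re]{Re} A. Reznikov, \emph{Characteristic classes in symplectic topology}, Selecta Math. 3 (1997).
\bibitem[Sa]{Sa} M. Sato, \emph{Theory of prehomogeneous vector spaces (algebraic part)}, Nagoya Math. J. 120 (1990).
\bibitem[Se]{Se} P. Seidel, \emph{On the group of symplectic automorphisms of $\C P^m\times\C P^n$}, arXiv:math/9803085.
\bibitem[Tu]{Tu} V. Turaev, \emph{Homotopy Quantum Field Theory}, European Mathematical Society, 2010.
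\end{thebibliography}

\end{document}
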